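\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[mathscr]{euscript}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsubsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\LocSys}{\on{LocSys}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\IC}{\on{IC}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\tp}{\on{top}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Shv}{\mathsf{Shv}}
\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\IndCoh}{\mathsf{IndCoh}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
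\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cG}{\check{G}}
\newcommand{\cg}{\check{\mathfrak{g}}}
\newcommand{\sotimes}{\overset{!}{\otimes}}
\renewcommand{\subset}{\subseteq}

\begin{document}

\frenchspacing

\title{A Casselman criterion for automorphic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Derived Satake at a point of the curve singles out the tempered sheaves on $\Bun_G$, and more generally filters automorphic sheaves by nilpotent orbits of the dual group. We show that these notions are growth conditions at the cusp. A compact sheaf is tempered exactly when its $!$-restrictions to the Harder-Narasimhan strata are uniformly bounded above. For any compact sheaf, the best convex bound on the degrees of these restrictions comes from $\mathfrak{sl}_2$-triples, and such bounds determine the whole filtration. This holds for $D$-modules and for $\ell$-adic sheaves, with arbitrary level structure. We deduce that tempered sheaves form a tensor ideal and stay tempered on restriction to any reductive subgroup.
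\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main theorem}

\subsubsection{}

Fix an algebraically closed field $k$, a smooth connected projective curve $X$ of genus $g$, a connected reductive group $G$, and an effective divisor $D \subset X$, which may be empty. Let $\sY = \Bun_{G,D}$ be the stack of $G$-bundles on $X$ trivialized along $D$.

We write $\Shv$ for either $D$-modules, if $k$ has characteristic $0$, or ind-constructible $\overline{\mathbb{Q}}_\ell$-sheaves, if $\ell$ is invertible in $k$. We always use the perverse $t$-structure, and we put:
\[
\tp(\sF) \coloneqq \inf\{m \mid \sF \in \Shv^{\leq m}\}.
\]

Let $\Lambda \supseteq \Lambda^+$ be the coweights and dominant coweights of $G$, let $W$ be the Weyl group, and let $2\rho$ be the sum of the positive roots. Let $\cG$ be the dual group and $\sN \subset \cg$ its nilpotent cone.

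\subsubsection{}

For $D$-modules and $D = \emptyset$, the geometric Langlands equivalence \cite{glc} reads:
\[
\Shv(\Bun_G) \simeq \IndCoh_{\on{Nilp}}(\LocSys_{\cG}).
\]
Singular support filters the right side by the closed invariant subsets $Z \subset \sN$, starting from $\QCoh(\LocSys_{\cG})$. This filtration is the geometric form of Arthur's $SL_2$.

Arinkin and Gaitsgory \cite[\S 12]{ag} showed how to see it on the left side. For any $x \in X \setminus D$, the derived Hecke action at $x$ defines subcategories:
\[
\Shv(\sY)_{x,Z} \subset \Shv(\sY)
\]
in all of our settings; see \S \ref{ss:satake}. We call this the \emph{Arthur filtration}. Objects of $\Shv(\sY)_{x,\{0\}}$ are called \emph{tempered}.

In harmonic analysis, temperedness is a growth condition, and Casselman's criterion \cite{casselman} reads it off from the exponents at infinity. The definition in \cite{ag} is of a different nature: it is phrased on the dual side of derived Satake, and it does not say what a tempered sheaf looks like on $\Bun_G$. This paper answers that question.

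\subsubsection{}

Each $G$-bundle $P$ has a Harder-Narasimhan type $\kappa(P)$, which is a dominant rational coweight. Let $i_\kappa:\sY_\kappa \to \sY$ be the reduced stratum of type $\kappa$.

\begin{thm}\label{t:temp}

A compact object $\sF \in \Shv(\sY)$ is tempered if and only if:
\begin{equation}\label{eq:bounded}
\sup_\kappa \, \tp(i_\kappa^! \sF) < \infty.
\end{equation}
The objects satisfying \eqref{eq:bounded}, compact or not, are tempered, and they generate the tempered category under colimits.

\end{thm}

Condition \eqref{eq:bounded} involves neither a point of $X$, nor Hecke functors, nor the dual group. Together with \cite{glc}, the theorem identifies perfect complexes on $\LocSys_{\cG}$ with the compact $D$-modules satisfying \eqref{eq:bounded}.

\subsubsection{}

Theorem \ref{t:temp} is the first case of a statement about all rates of growth. By a \emph{seminorm} we always mean a $W$-invariant seminorm on $\Lambda_{\bR}$.

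\begin{defin}

Let $\nu$ be a seminorm. An object $\sF \in \Shv(\sY)$ has \emph{exponent at most $\nu$} if there is a constant $C$ with $\tp(i_\kappa^!\sF) \leq \nu(\kappa) + C$ for all $\kappa$.

\end{defin}

For a nilpotent orbit $\bO \subset \sN$, let $h_{\bO}$ be the dominant neutral element of an associated $\mathfrak{sl}_2$-triple. It is a linear function on $\Lambda$, so we can set:
\[
\nu_{\bO}(\lambda) \coloneqq \max_{w \in W} \langle h_{\bO}, w\lambda \rangle,
\qquad
\nu_Z \coloneqq \max_{\bO \subset Z} \nu_{\bO},
\qquad
\sN_\nu \coloneqq \bigcup_{\nu_{\bO} \leq \nu} \bO.
\]
The functions $\nu_{\bO}$ and $\nu_Z$ are seminorms, with $\nu_\emptyset = 0$. The set $\sN_\nu$ is closed by Lemma \ref{l:ideal}, and $\sN_0 = \{0\}$. The largest of the $\nu_{\bO}$ is $\nu_{\reg}$, which equals $2\rho$ on the dominant cone.

Here is our main result.

\begin{thm}\label{t:main}

Let $x \in X \setminus D$ and let $\nu$ be a seminorm.

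\begin{enumerate}

\item The subcategory of $\Shv(\sY)$ generated under colimits by the objects of exponent at most $\nu$ is $\Shv(\sY)_{x,\sN_\nu}$.

\item A compact object of $\Shv(\sY)$ lies in $\Shv(\sY)_{x,\sN_\nu}$ if and only if it has exponent at most $\nu$.

\end{enumerate}

\end{thm}

\subsection{Consequences}

The corollaries below are proved in \S \ref{s:cor}.

\subsubsection{}

There is a continuum of seminorms, but there are only finitely many nilpotent orbits. Theorem \ref{t:main} therefore forces the rates of growth at the cusp to have the form that Arthur's conjectures suggest.

\begin{cor}\label{c:exponents}

For each compact $\sF \in \Shv(\sY)$, there is a least seminorm $\nu$ such that $\sF$ has exponent at most $\nu$. It equals $\nu_Z$, where $Z \subset \sN$ is the smallest closed invariant subset with $\sF \in \Shv(\sY)_{x,Z}$.

\end{cor}

For instance, if $\sF$ is compact and the integers $\tp(i_\kappa^!\sF)$ grow sublinearly, then they are bounded above.

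\subsubsection{}

Not every closed invariant subset of $\sN$ has the form $\sN_\nu$. Still, these subsets separate the orbits, and that is enough to recover every step of the filtration.

\begin{cor}\label{c:indep}

For every closed invariant $Z \subset \sN$, the subcategory $\Shv(\sY)_{x,Z}$ is determined by the growth conditions above. In particular, it does not depend on $x$.

\end{cor}

We may thus write $\Shv(\sY)_Z$.

\subsubsection{}

Growth conditions behave well under operations that do not commute with Hecke functors. This gives geometric versions of estimates of the kind considered by Clozel \cite{clozel} and Venkatesh \cite{venkatesh} for tensor products and restrictions of representations.

\begin{cor}\label{c:operations}

\begin{enumerate}

\item If $\nu_1 + \nu_2 - \nu_{\reg} \leq \nu$, then:
\[
\Shv(\sY)_{\sN_{\nu_1}} \sotimes \Shv(\sY)_{\sN_{\nu_2}} \subset \Shv(\sY)_{\sN_\nu}.
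\]
In particular, each $\Shv(\sY)_{\sN_\nu}$ is an ideal for $\sotimes$. The $!$-tensor product of a tempered sheaf with an arbitrary sheaf is tempered.

\item If $G$ is almost simple, there is an integer $n$, depending only on $G$, such that the $!$-tensor product of any $n$ objects of $\Shv(\sY)_{\sN \setminus \bO_{\reg}}$ is tempered.

\item Let $H \subset G$ be a connected reductive subgroup, and let $f:\Bun_{H,D} \to \Bun_{G,D}$ be the induced map. Let $\nu$ and $\nu'$ be seminorms for $G$ and $H$ with $\nu - \nu_{\reg}^G \leq \nu' - \nu_{\reg}^H$ on the coweights of $H$. Then $f^!$ maps $\Shv(\Bun_{G,D})_{\sN_\nu}$ into $\Shv(\Bun_{H,D})_{\sN_{\nu'}}$. In particular, $f^!$ preserves temperedness.

\end{enumerate}

\end{cor}

\subsection{Relation to earlier work}

\subsubsection{}

For $D$-modules with $D = \emptyset$ and $Z = \{0\}$, independence of $x$ was conjectured in \cite{ag} and proved by F\ae rgeman and Raskin \cite{fr1}, whose paper is our starting point. They compare different points by means of Gaitsgory's spectral action. In the introduction to \cite{fr2}, they remark that they do not know how to adapt this argument to all $\ell$-adic sheaves. Our proofs use neither the spectral action nor the Langlands equivalence.

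\subsubsection{}

The closest predecessor of Theorem \ref{t:temp} is Beraldo's geometric Ramanujan theorem \cite{beraldo}: a $D$-module that is $*$-extended from a quasi-compact open substack of $\Bun_G$ is tempered. In our terms, this is the case where almost all $i_\kappa^!\sF$ vanish.

Beraldo points out that temperedness can therefore depend only on behavior at infinity. He also explains that $*$-extensions should in general generate less than the tempered category. Theorem \ref{t:temp} determines exactly which behavior at infinity is allowed.

\subsubsection{}

A different geometric description is given in \cite{fr2}. For $D$-modules with nilpotent singular support, it characterizes the \emph{anti}-tempered objects microlocally. Lysenko \cite{lysenko} has conjectured an extension to special orbits.

The arithmetic meaning of the Arthur filtration is the subject of \cite{glr1} and \cite{glr2}. The latter proves the unramified Arthur-Ramanujan conjecture over function fields; see \cite{openai} for finite level. We do not use these works, and we prove nothing here about automorphic functions.

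\subsection{Outline of the argument}

\subsubsection{}

We compare both sides of Theorem \ref{t:main} with a third condition, modeled on the bounds for matrix coefficients in \cite{chh}. It asks that, locally on $\sY$, the Hecke translate $\IC_\lambda \star \sF$ lie in degrees $\leq \nu(\lambda)+C$.

\subsubsection{}

To pass from growth at the cusp to this bound, we cut the Hecke correspondence into pieces according to the modified bundle. The dimensions of the pieces tend to infinity with $\lambda$. The main observation is that, for a suitable stratification of $\sY$, every piece is affine over a flag variety of \emph{bounded} dimension. Artin vanishing then loses only a constant. Affineness of Hecke correspondences was used in a similar spirit by Sawin and Templier \cite{st}.

For the converse, we use that Iwahori-Hecke functors act by translations near the cusp.

\subsubsection{}

The comparison of the Hecke bound with the Arthur filtration is local. One direction is a nilpotence argument, related to \cite[Lemma 12.8.10]{ag}. The other reduces to the fact that $h$ has non-negative weights on the kernel of $e$ in a representation of $\mathfrak{sl}_2$. The same fact is behind the temperedness criterion of Kazhdan and Lusztig \cite{kl}. For $Z = \{0\}$, the resulting estimate is a relative of the exactness theorem for Hecke functors in \cite{fr2}.

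\section{Preliminary material}

We fix $T \subset B \subset G$ and a $W$-invariant norm on $\Lambda_{\bR}$. We write $\mu^+$ for the dominant conjugate of $\mu$, and $\check{\rho}$ for half the sum of the positive coroots. We write $\mu \leq \mu'$ if $\mu' - \mu$ is a non-negative real combination of simple coroots. If $\mu \leq \mu'$ are both dominant, then $\nu(\mu) \leq \nu(\mu')$ for any seminorm $\nu$.

Test schemes are separated and of finite type over $k$. The letter $C$ denotes a constant that may change from line to line. It never depends on the coweights or strata that are varying.

\subsection{Sheaves in bounded dimension}

\subsubsection{}

Our conventions for sheaves on stacks are those of \cite{agkrrv}. We use two standard facts throughout. If $f$ is smooth of relative dimension $r$, then $f^![-r]$ is $t$-exact. If $f$ is affine, then $f_*$ is right $t$-exact (Artin vanishing).

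\begin{lem}\label{l:bounded}

For each $n$ there is a constant $c_n$ with the following property. Let $f:S' \to S$ be a map of schemes of dimension $\leq n$, and let $\sG \in \Shv(S)$. Then $\tp(f^!\sG) \leq \tp(\sG)+c_n$. If $f$ is surjective, then also $\tp(\sG) \leq \tp(f^!\sG)+c_n$.

\end{lem}

\begin{proof}

A closed subset of an affine scheme of dimension $\leq n$ is the zero set of $n+1$ functions. By Artin vanishing, $!$-restriction to the zero set of one function raises $\tp$ by at most $1$. This proves the first claim for locally closed embeddings. In general, factor $f$ through its graph. The pullback of $\sG$ to $S' \times S$ is $\omega_{S'} \boxtimes \sG$, and $\tp(\omega_{S'}) \leq 0$.

Suppose $f$ is surjective. Stratify $S$ by smooth affine $j_i:S_i \to S$, each admitting a locally closed $S_i' \subset S'$ that is a finite \'etale cover of $S_i$ up to universal homeomorphism. Then $\sG$ is a finite extension of the objects $j_{i,*}j_i^!\sG$. Each $j_i^!\sG$ is a retract of the pushforward of its pullback to $S_i'$. Now apply Artin vanishing to $j_i$, and the first claim to $S_i' \to S'$.
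\end{proof}

\subsection{Harder-Narasimhan strata}

\subsubsection{}

A $B$-bundle has \emph{degree} $\mu \in \Lambda$ if the line bundle $\sL_\alpha$ attached to each character $\alpha$ has degree $\langle \alpha,\mu\rangle$. We recall the following from \cite{schieder} and \cite[\S 7]{dg}; it holds in every characteristic.

The strata $\sY_\kappa$ are locally closed and quasi-compact, and a quasi-compact open substack meets finitely many of them. Every $B$-reduction of $P$ has degree $\leq \kappa(P)$. Some $B$-reduction of $P$ has degree within a fixed distance $C$ of $\kappa(P)$; we call such a reduction \emph{good}. To find one, refine the canonical parabolic reduction, using that semistable bundles for a Levi subgroup form a bounded family up to central twists.

\subsubsection{}

We record two consequences. First, there is a constant $C_0$ with:
\begin{equation}\label{eq:dims}
\dim \sY_\kappa \leq -\langle 2\rho,\kappa\rangle + C_0,
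\qquad
h^0(X,\fg_P) \leq \langle 2\rho,\kappa(P)\rangle + C_0.
\end{equation}
Indeed, $\Bun_B^\mu$ has dimension $(g-1)\dim B - \langle 2\rho,\mu\rangle$ and is representable over $\Bun_G$, and finitely many such stacks with $\mu$ near $\kappa$ cover the stratum. For the second bound, a good reduction filters $\fg_P$ by the root line bundles $\sL_\alpha$ and copies of $\sO_X$.

Second, if $P$ has a $B$-reduction of degree $\mu$, then:
\begin{equation}\label{eq:sandwich}
\mu \leq \kappa(P) \leq \mu^+ + C\check{\rho}.
\end{equation}
To see this, let $\mu'$ be the degree of a good reduction and let $\omega$ be a dominant character. Twist the Weyl module of highest weight $\omega$ by $P$. The result is filtered by line bundles of degree $\leq \langle\omega,\mu^+\rangle$, and it contains a line bundle of degree $\langle\omega,\mu'\rangle$. Hence $\mu' \leq \mu^+$.

\subsubsection{}

Exponents can be tested on families of bounded dimension.

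\begin{lem}\label{l:test}

An object $\sF \in \Shv(\sY)$ has exponent at most $\nu$ if and only if for each $n$ there is a constant $C_n$ such that:
\begin{equation}\label{eq:test}
\tp(s^!\sF) \leq \max_{P \in s(S)} (\nu - \nu_{\reg})(\kappa(P)) + C_n
\end{equation}
for every scheme $S$ of dimension $\leq n$ and every $s:S \to \sY$.

In that case there is a constant $C$ such that:
\begin{equation}\label{eq:thin}
\tp(i^!\sF) \leq \max_{P \in \sY'} \nu(\kappa(P)) + C
\end{equation}
for every quasi-compact locally closed $i:\sY' \to \sY$ on which $h^0(X,\fg_P)$ is constant.

\end{lem}

\begin{proof}

Let $\sY' \subset \sY$ be quasi-compact and locally closed, and let $a$ be the maximum of $h^0(X,\fg_P)$ on it. Call $\sY'$ \emph{thin} if $a \leq \langle 2\rho,\kappa(P)\rangle + C_0$ for all $P \in \sY'$. By \eqref{eq:dims}, the strata $\sY_\kappa$ are thin, and so are the substacks in \eqref{eq:thin}. Moreover, a thin substack has dimension $\leq -a+2C_0$.

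Near any point $P$, we can slice a smooth chart of $\sY$ until its tangent space maps isomorphically to $H^1(X,\fg_P(-D))$. It is then smooth over $\sY$ of relative dimension $h^0(X,\fg_P(-D))$. So a thin $\sY'$ has a smooth cover $u:U \to \sY'$ of relative dimension $\leq a$, with $\dim U \leq 2C_0$.

Assume \eqref{eq:test}. Applying it to $u$ gives \eqref{eq:thin} for all thin $\sY'$. In particular, $\sF$ has exponent at most $\nu$.

Conversely, assume $\sF$ has exponent at most $\nu$. By Lemma \ref{l:bounded}, it suffices to prove \eqref{eq:test} when $S$ is reduced and maps into a single $\sY_\kappa$. Take $u:U \to \sY_\kappa$ as above. Its relative dimension is everywhere at least $-\dim \sY_\kappa$, so \eqref{eq:dims} gives:
\[
\tp(u^!i_\kappa^!\sF) \leq \nu(\kappa) - \langle 2\rho,\kappa\rangle + C.
\]
The map $s$ lifts to $U$ over an \'etale cover of $S$, and Lemma \ref{l:bounded} finishes the proof.
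\end{proof}

\subsection{Derived Satake}\label{ss:satake}

\subsubsection{}

Fix $x \in X \setminus D$, with completed local ring $O = k[[t]]$ and fraction field $K$. Let $\sH_x^{sph}$ be the ind-completion of the category of $G(O)$-equivariant constructible complexes on $\Gr_G = G(K)/G(O)$. It acts on $\Shv(\sY)$, and we denote the action by $\star$.

Identify $\cg$ with its dual. Let $A = \on{Sym}(\cg[-2])$, viewed as the ring of functions on $\cg$ with linear functions in degree $2$. The derived Satake theorem (\cite{bf}, \cite[\S 12]{ag}) is a monoidal equivalence:\footnote{We quote three local results: this one, Theorem \ref{t:ab}, and Theorem \ref{t:abg}. They concern only complexes that are constant along Schubert cells, so they pass between our sheaf theories by the Riemann-Hilbert correspondence and \cite[\S 6]{bbd}.}
\[
\sH_x^{sph} \simeq A\text{--}\mathsf{mod}^{\cG}, \qquad \IC_\lambda \mapsto V^\lambda \otimes A.
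\]
Here $V^\lambda$ is the irreducible representation of highest weight $\lambda$. We identify the two categories.

\subsubsection{}\label{sss:supports}

For a closed invariant $Z \subset \sN$, let $\Gamma_Z \to A$ be the local cohomology of $A$ along $Z$. By definition, $\Shv(\sY)_{x,Z}$ consists of those $\sF$ for which $\Gamma_Z \star \sF \to \sF$ is an isomorphism. The object $\Gamma_{\{0\}}$ acts as the tempered unit of \cite{fr1}.

We have $\Gamma_Z \star \Gamma_{Z'} = \Gamma_{Z \cap Z'}$, and $\Gamma_Z \star -$ is right adjoint to the inclusion of $\Shv(\sY)_{x,Z}$. If $I_Z$ is the ideal of $Z$, then:
\begin{equation}\label{eq:koszul}
\Gamma_Z = \underset{n}{\on{colim}} \ \sK_n, \qquad \sK_n = R\!\on{Hom}_A(A/I_Z^n,A).
\end{equation}
Each $\sK_n$ is compact, and its cohomology is supported on $Z$.

\subsubsection{}\label{sss:duality}

The category $A\text{--}\mathsf{mod}^{\cG}$ is self-dual. Thus every continuous functor $\Phi:\sH_x^{sph} \to \Vect$ has the form:
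\[
\Phi(\sK) = (\sK \otimes_A M_\Phi)^{\cG}
\]
for a unique equivariant $A$-module $M_\Phi$. Explicitly, $M_\Phi = \bigoplus_\lambda \Phi(\IC_\lambda) \otimes (V^\lambda)^*$.

\subsection{Intermediate results}

\subsubsection{}

The following condition mediates between the two sides of Theorem \ref{t:main}.

\begin{defin}

An object $\sF \in \Shv(\sY)$ is \emph{$\nu$-bounded at $x$} if for each quasi-compact open $\Omega \subset \sY$ there is a constant $C_\Omega$ with:
\[
\tp\big((\IC_\lambda \star \sF)|_\Omega\big) \leq \nu(\lambda) + C_\Omega
\quad \text{for all } \lambda \in \Lambda^+.
\]

\end{defin}

The geometric part of the paper is the next result, proved in \S \ref{s:geom}.

\begin{thm}\label{t:hecke}

An object of $\Shv(\sY)$ has exponent at most $\nu$ if and only if it is $\nu$-bounded at $x$.

\end{thm}

\subsubsection{}

The spectral part consists of two propositions, proved in \S \ref{s:spec}.

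\begin{prop}\label{p:support}

If $\sF$ is $\nu$-bounded at $x$, then $\sF \in \Shv(\sY)_{x,\sN_\nu}$.

\end{prop}

\begin{prop}\label{p:kernel}

Let $\sK \in \sH_x^{sph}$ be compact, with cohomology supported on a closed invariant $Z \subset \sN$. Then there is a constant $C$ such that:
\[
\tp(\IC_\lambda \star \sK \star \sF) \leq \tp(\sF) + \nu_Z(\lambda) + C
\]
for all $\lambda \in \Lambda^+$ and $\sF \in \Shv(\sY)$.

\end{prop}

\subsubsection{}

These three statements give the main theorem.

\begin{proof}[Proof of Theorem \ref{t:main}]

Put $Z = \sN_\nu$, so that $\nu_Z \leq \nu$. By Theorem \ref{t:hecke} and Proposition \ref{p:support}, objects of exponent at most $\nu$ lie in $\Shv(\sY)_{x,Z}$. This subcategory is closed under colimits.

Conversely, let $\sF \in \Shv(\sY)_{x,Z}$. By \eqref{eq:koszul}, we have:
\[
\sF = \underset{n,m}{\on{colim}} \ \sK_n \star \tau^{\leq m}\sF.
\]
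Each term has exponent at most $\nu$, by Proposition \ref{p:kernel} and Theorem \ref{t:hecke}. If $\sF$ is compact, it is a retract of one of the terms.
\end{proof}

\begin{rem}\label{r:all}

The fibers of the Hecke correspondence of type $\lambda$ have dimension $\langle 2\rho,\lambda\rangle$. So every object that is bounded above is $\nu_{\reg}$-bounded at $x$, and $\Shv(\sY)_{x,\sN} = \Shv(\sY)$.

\end{rem}

\section{Proof of Theorem \ref{t:hecke}}\label{s:geom}

\subsection{Setup}

\subsubsection{}

Let $\on{Hk}^{\leq\lambda}$ be the stack of pairs $P,P' \in \sY$, where $P'$ is a modification of $P$ at $x$ of type $\leq \lambda$. Let $p$ and $q$ be the projections to $P$ and $P'$. Both are locally trivial fibrations in Schubert varieties, and:
\[
\IC_\lambda \star \sF = p_*(\sF \,\widetilde{\boxtimes}\, \IC_\lambda).
\]
The twisted product is formed along $q$ and is $t$-exact in $\sF$.

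\subsubsection{}

A good reduction of $P$, of degree $\mu$, induces a $B$-reduction of $P'$. The latter has degree $\mu - \eta$ for some weight $\eta$ of $V^\lambda$. By \eqref{eq:sandwich}, we obtain:
\begin{equation}\label{eq:propagation}
\nu(\kappa(P')) \leq \nu(\kappa(P)) + \nu(\lambda) + C.
\end{equation}

\subsection{Step 1}

We show that an object of exponent at most $\nu$ is $\nu$-bounded at $x$.

\subsubsection{Splitting types}

Choose a non-constant rational function $z$ on $X$ that is regular at $x$, and let $\Theta$ be its divisor of poles. The \emph{splitting type} of $P$ is the function:
\[
w: j \mapsto h^0(X,\fg_P(j\Theta)), \qquad j \in \mathbb{Z}.
\]
It records the isomorphism class of the vector bundle $z_*\fg_P$ on $\mathbb{P}^1$.

Let $i_w:\sY^w \to \sY$ be the reduced locus of splitting type $w$. By semicontinuity, these loci give a finite stratification of any quasi-compact open substack. Let $p_w:q^{-1}(\sY^w)_{\mathrm{red}} \to \sY$ be the restriction of $p$.

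\begin{lem}\label{l:affine}

The map $p_w$ is an affine morphism followed by a smooth projective morphism of relative dimension $\leq d \coloneqq (\dim G \cdot \deg\Theta)^2$. Hence $p_{w,*}$ raises $\tp$ by at most $d$, whatever $\lambda$ and $w$ may be.

\end{lem}

\begin{proof}

Write $\sE = \fg_P$ and $\sE' = \fg_{P'}$. These bundles are identified near $\Theta$. Multiplication by $z^j$ identifies $\sE_\Theta \coloneqq H^0(\Theta,\sE|_\Theta)$ with $H^0(X,\sE(j\Theta)/\sE((j-1)\Theta))$. Let $F_j \subset \sE_\Theta$ be the image of $H^0(X,\sE'(j\Theta))$.

Since $z$ maps $H^0(X,\sE'(j\Theta))$ to $H^0(X,\sE'((j+1)\Theta))$, we have $F_j \subset F_{j+1}$. The dimensions of the $F_j$ are prescribed by $w$. So $F_\bullet$ defines a map $\psi$ from $q^{-1}(\sY^w)_{\mathrm{red}}$ to a bundle of partial flags in $\sE_\Theta$ over $\sY$. We must show that $\psi$ is affine.

Base change along an affine chart $S \to \sY$, and let $H$ be the resulting pullback of $\on{Hk}^{\leq\lambda}$. It is proper over $S$. Choose $n$ such that $\sE' \subset \sE(nx)$ at all points of $H$. Then choose $m$ so large that, at all points of $H$:

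\begin{itemize}
\item $H^0(X,\sE(nx-m\Theta)) = 0$;
\item $\sE'(m\Theta)$ is globally generated and has no $H^1$.
\end{itemize}

\noindent For $-m \leq j \leq m$, let $\sV_j$ be the vector bundle on $S$ with fibers $H^0(X,\sE(j\Theta)/\sE(-m\Theta))$. The spaces $\sW = H^0(X,\sE'(m\Theta))$ form a subbundle of the pullback of $\sV_m$ to $H$. We get a proper map from $H$ to a Grassmannian bundle of $\sV_m$.

This map is injective on geometric points. Indeed, $H^0(X,\sE(nx+m\Theta))$ injects into $\sV_m$, so the subspace $\sW \subset \sV_m$ determines a space of rational sections of $\sE$. These sections generate $\sE'(m\Theta)$, so they determine the lattice $\sE'$ at $x$. That lattice determines a point of a given connected component of $\Gr_G$. Hence the map is finite.

Finally, $\sW \cap \sV_j = H^0(X,\sE'(j\Theta))$. So the locus of splitting type $w$ in $H$, if non-empty, is the preimage of the locus $\Sigma$ where $\dim(\sW \cap \sV_j) = w(j)$ for $|j| \leq m$. The fibers of $\Sigma$ over $S$ are orbits of the stabilizer of the flag $\sV_\bullet$. Passing to the associated graded makes $\Sigma$ a bundle of affine spaces over a product of Grassmannians of the $\sV_j/\sV_{j-1}$. Our flag bundle is closed in this product, and the associated graded of $\sW$ is $F_\bullet$. Therefore $\psi$ is affine.
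\end{proof}

\subsubsection{}

Now let $\sF$ have exponent at most $\nu$, and let $\Omega \subset \sY$ be quasi-compact and open. The restriction of $\IC_\lambda \star \sF$ to $\Omega$ depends only on the restriction of $\sF$ to the quasi-compact open $\Omega_\lambda = q(p^{-1}(\Omega))$. Over $\Omega$, it is a finite extension of the objects:
\[
p_{w,*}(i_w^!\sF \,\widetilde{\boxtimes}\, \IC_\lambda).
\]

By \eqref{eq:propagation}, we have $\nu(\kappa(P')) \leq \nu(\lambda)+C_\Omega$ for all $P' \in \Omega_\lambda$. The function $h^0(X,\fg_{P'})$ is constant on $\sY^w$. So \eqref{eq:thin} shows that $i_w^!\sF$ lies in degrees $\leq \nu(\lambda)+C_\Omega+C$ on $\sY^w \cap \Omega_\lambda$. By Lemma \ref{l:affine}, each of the objects above lies in degrees $\leq \nu(\lambda)+C_\Omega+C+d$ on $\Omega$. The same bound holds for their extension, as required.

\subsection{Step 2}

We now assume that $\sF$ is $\nu$-bounded at $x$, and show that it has exponent at most $\nu$.

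\subsubsection{Wakimoto sheaves}

Let $I \subset G(O)$ be the Iwahori subgroup attached to $B$. Let $\pi:\sY^I \to \sY$ be the bundle of $B$-reductions at $x$. The category $D^b_I(G(K)/I)$ acts on $\Shv(\sY^I)$.

It contains the Wakimoto sheaves $J_\eta$ for $\eta \in \Lambda$, which satisfy $J_\eta \star J_{\eta'} = J_{\eta+\eta'}$. For dominant $\lambda$, the object $J_\lambda$ is the $*$-extension of the constant perverse sheaf on the cell $It^\lambda I/I$.\footnote{The opposite convention also appears in the literature. Inversion on $G(K)$ exchanges the two.} It also contains Gaitsgory's central sheaves $\sZ(V)$, and $\sZ(V^\lambda)$ pushes forward to $\IC_\lambda$ on $\Gr_G$ \cite{central}. Hence:
\begin{equation}\label{eq:central}
\sZ(V^\lambda) \star \pi^!\sF = \pi^!(\IC_\lambda \star \sF).
\end{equation}

Let $\sB$ be the flag variety of $\cG$. We index its equivariant line bundles $\sO(\eta)$ so that $\sO(\eta)$ is globally generated for dominant $\eta$.

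\begin{thm}[Arkhipov-Bezrukavnikov, {\cite[\S 3]{ab}}]\label{t:ab}

There is a triangulated functor $D^b\on{Coh}^{\cG}(\sB) \to D^b_I(G(K)/I)$ that sends $V \otimes \sO(\eta)$ to $J_\eta \star \sZ(V)$.

\end{thm}

The functor in \cite{ab} is defined on the Springer resolution, and we have composed it with pullback from $\sB$.

\begin{lem}\label{l:wakimoto}

For each quasi-compact open $\Omega \subset \sY^I$, there is a constant $C$ such that $\tp\big((J_\eta \star \pi^!\sF)|_\Omega\big) \leq \nu(\eta)+C$ for all $\eta \in \Lambda$.

\end{lem}

\begin{proof}

The structure sheaf of the diagonal in $\sB \times \sB$ has an equivariant left resolution by bundles $V_i \otimes \sO(\xi_i) \boxtimes \sO(\xi_i')$, with $V_i$ finite dimensional. Equivariant coherent sheaves on $\sB \times \sB$ have finite homological dimension. So the structure sheaf of the diagonal is a retract of a finite stupid truncation of this resolution.

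Apply these kernels to $\sO(\eta)$. We find that $\sO(\eta)$ is a retract of an extension of the objects:
\[
V_i \otimes R\Gamma(\sB,\sO(\eta+\xi_i')) \otimes \sO(\xi_i)[i],
\]
where $i$ runs through a finite set independent of $\eta$. By Borel-Weil-Bott, the complex $V_i \otimes R\Gamma(\sB,\sO(\eta+\xi_i'))$ lies in degrees $\leq \dim\sB$, and its constituents $V^\lambda$ satisfy $\nu(\lambda) \leq \nu(\eta)+C$.

By Theorem \ref{t:ab} and \eqref{eq:central}, it remains to bound $J_{\xi_i} \star \pi^!(\IC_\lambda \star \sF)$ on $\Omega$ for these $\lambda$. Each of the finitely many functors $J_{\xi_i} \star -$ has finite amplitude, and its value on $\Omega$ depends only on a fixed quasi-compact open substack. The hypothesis on $\sF$ now gives the claim.
\end{proof}

\subsubsection{Moving away from the cusp}

We will verify \eqref{eq:test}. By Lemma \ref{l:bounded}, we may replace $S$ by a scheme of dimension $\leq n$ surjecting onto it, and treat its components separately. So we may assume that $S$ is affine, that it maps to a single stratum $\sY_\kappa$, and that the family $P$ has a good reduction $P_B$ of degree $\mu$. We may also trivialize $P_B$ on the formal disc at $x$. The reduction gives a lift $\widetilde{s}:S \to \sY^I$ of $s$.

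We claim that there is a $\lambda \in \Lambda^+$ with the following properties.

\begin{enumerate}[(i)]
\item The coweight $\mu-\lambda$ lies in a finite set independent of $\kappa$ and $s$.
\item For every root $\beta$ with $\langle\beta,\lambda\rangle > 0$, we have $\langle\beta,\mu-\lambda\rangle > 2g-2+\deg D$.
\end{enumerate}

\noindent Choose $b > 0$ and $\omega_i \in \Lambda$ with $\langle\alpha_j,\omega_i\rangle = b\delta_{ij}$ for the simple roots $\alpha_j$. For a large constant $L$, put:
\[
n_i = \max\big(0,\lfloor(\langle\alpha_i,\mu\rangle - L)/b\rfloor\big).
\]
Let $\lambda$ be $\sum n_i\omega_i$ plus a central coweight. As $\mu$ is near the dominant cone, the numbers $\langle\alpha_i,\mu-\lambda\rangle$ lie in $[-C,L+b]$, with $C$ independent of $L$. So (i) holds for a suitable central part. If $n_i > 0$, then $\langle\alpha_i,\mu-\lambda\rangle \geq L$. Every root in (ii) involves such an $\alpha_i$, so (ii) holds once $L$ is large.

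Let $s_0:S \to \sY^I$ be the modification of $\widetilde{s}$ by $t^\lambda$. The new family has a $B$-reduction of degree $\mu-\lambda$. By (i), the map $s_0$ lands in a quasi-compact open $\Omega \subset \sY^I$ that is independent of $\kappa$ and $s$.

\begin{lem}\label{l:translation}

For $\sG \in \Shv(\sY^I)$, we have $\widetilde{s}^{\,!}(J_\lambda \star \sG) \simeq s_0^!\sG[\langle 2\rho,\lambda\rangle]$.

\end{lem}

\begin{proof}

Put $r = \langle 2\rho,\lambda\rangle$. Let $N_\lambda \subset B$ be the normal unipotent subgroup whose roots are those in (ii). Then:
\[
It^\lambda I/I = N_\lambda(O)/t^\lambda N_\lambda(O)t^{-\lambda} \simeq \mathbb{A}^r.
\]
Let $S' = S \times It^\lambda I/I$, and let $a:S' \to \sY^I$ be the family of modifications of $\widetilde{s}$. By base change, $\widetilde{s}^{\,!}(J_\lambda \star \sG)$ is the pushforward to $S$ of $a^!\sG[-r]$. For the projection $\on{pr}:S' \to S$, we have $\on{pr}_*\on{pr}^! = [2r]$. It therefore suffices to show that $a \simeq s_0 \circ \on{pr}$.

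Let $U$ be the group of sections over $X \times S'$ of the $P_B$-twist of $N_\lambda$ that are trivial along $D$. Its elements are automorphisms of $P$ preserving the level structure and the flag at $x$. We claim that $U$ acts transitively on the $S'$-points of $N_\lambda(O)/t^\lambda N_\lambda(O)t^{-\lambda}$.

Filter $N_\lambda$ by normal subgroups of $B$ with root groups as successive quotients. These quotients twist to the line bundles $\sL_\beta$. By (ii), neither $\sL_\beta(-D)$ nor $\sL_\beta(-D-\langle\beta,\lambda\rangle x)$ has $H^1$. The first vanishing lets us lift sections through the filtration. The second shows that sections of $\sL_\beta(-D)$ surject onto $\sL_\beta/\sL_\beta(-\langle\beta,\lambda\rangle x)$. The claim follows by induction along the filtration.

So some element of $U$ carries the constant point $t^\lambda$ to the tautological point. It gives the required isomorphism $s_0 \circ \on{pr} \simeq a$.
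\end{proof}

\subsubsection{}

Take $\sG = J_{-\lambda} \star \pi^!\sF$ in Lemma \ref{l:translation}. We get:
\[
s^!\sF \simeq s_0^!\sG[\langle 2\rho,\lambda\rangle].
\]
By Lemma \ref{l:wakimoto}, we have $\tp(\sG|_\Omega) \leq \nu(\lambda)+C$. Lift $s_0$ \'etale locally to a fixed chart of $\Omega$ and apply Lemma \ref{l:bounded}. This yields:
\[
\tp(s^!\sF) \leq \nu(\lambda) - \langle 2\rho,\lambda\rangle + C_n.
\]
Since $\lambda - \kappa$ is bounded, this is \eqref{eq:test}. Theorem \ref{t:hecke} is proved.

\section{Proofs of Propositions \ref{p:support} and \ref{p:kernel}}\label{s:spec}

\subsection{Degrees of covariants}

\subsubsection{}

Let $\widetilde{\sN} \subset \sB \times \sN$ be the Springer resolution, and put:
\[
R = \bigoplus_{\mu \in \Lambda^+} R_\mu, \qquad R_\mu = \Gamma(\widetilde{\sN},\sO(\mu)).
\]
We grade $R$ by letting $c \in \mathbb{G}_m$ act on $\cg$ as $c^{-2}$. Then $R$ is a graded $A$-algebra, with $\Gamma(\sB,\sO(\mu))$ in degree $0$. This subspace generates $R_\mu$ over $A$ \cite{broer}, so $R$ is a finitely generated algebra.

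\begin{lem}\label{l:weights}

Suppose a copy of $V^\lambda$ in $R_\mu$ has degree $d$, and does not vanish identically on the points of $\widetilde{\sN}$ above an orbit $\bO$. Then $d \leq \nu_{\bO}(\lambda)$.

\end{lem}

\begin{proof}

Take $e \in \bO$ and complete it to an $\mathfrak{sl}_2$-triple with neutral element $h$. The cocharacter $\gamma(c) = (c^h,c)$ of $\cG \times \mathbb{G}_m$ fixes $e$, so it acts on the Springer fiber $\sB_e$. Choose a $\gamma$-eigenvector $v \in V^\lambda$ and a point of $\sB_e$ where $v$ does not vanish. The weight of $v$ is at least $d - \nu_{\bO}(\lambda)$.

The $\gamma$-orbit of this point extends to an equivariant map $\mathbb{P}^1 \to \sB_e$. The weight of a non-zero eigensection of a line bundle on $\mathbb{P}^1$ lies between the weights of the fibers at $0$ and $\infty$. These two points map to Borel subalgebras containing $h$ and $e$. As $\sO(\mu)$ is globally generated, its fiber at such a Borel is dual to a stable line in a representation of $\cG$. That line is killed by $e$, so its $h$-weight is non-negative. Hence $v$ has weight $\leq 0$.
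\end{proof}

\subsubsection{}

Let $I_\nu \subset A$ be the ideal generated by all subrepresentations $V^\eta \subset A^d$ with $d > \nu(\eta)$.

\begin{lem}\label{l:ideal}

The zero set of $I_\nu$ is $\sN_\nu$.

\end{lem}

\begin{proof}

The ideal contains the invariants of positive degree, so its zero set lies in $\sN$. It vanishes on $\sN_\nu$ by Lemma \ref{l:weights} with $\mu = 0$.

Now suppose $\bO \not\subset \sN_\nu$. Choose $\lambda \in \Lambda^+$ with $n \coloneqq \nu_{\bO}(\lambda) > \nu(\lambda)$. Consider the map $\xi \mapsto \xi^n$ from $\cg$ to $\on{End}(V^\lambda)$. Its matrix coefficients lie in $A^{2n}$. Every constituent $V^\eta$ of $\on{End}(V^\lambda)$ has $\nu(\eta) \leq 2\nu(\lambda) < 2n$, so these coefficients lie in $I_\nu$. But $n$ is the top weight of $h_{\bO}$ on $V^\lambda$, so $e^n \neq 0$ on $V^\lambda$ for $e \in \bO$.
\end{proof}

\subsection{Proof of Proposition \ref{p:support}}

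\subsubsection{}

Let $u:U \to \sY$ be a smooth affine chart, and let $\sG \in \Shv(U)$ be compact. The functors $R\!\on{Hom}(\sG,u^!(-))$ are continuous and jointly conservative, and each raises $\tp$ by a bounded amount. Put:
\[
\Phi(\sK) = R\!\on{Hom}(\sG,u^!(\sK \star \sF)).
\]
It is enough to show that $\Phi(\Gamma_{\sN_\nu}) \to \Phi(A)$ is an isomorphism. By \S \ref{sss:duality} and Lemma \ref{l:ideal}, this holds if the generators of $I_\nu$ act locally nilpotently on $H^*(M_\Phi)$.

\subsubsection{}

Since $\sF$ is $\nu$-bounded at $x$ and $\nu(-\lambda) = \nu(\lambda)$, the $V^\lambda$-isotypic part of $H^*(M_\Phi)$ lies in degrees $\leq \nu(\lambda)+C$.

Let $f \in V^\eta \subset A^d$ with $d > \nu(\eta)$, and let $m \in H^j(M_\Phi)$ be $V^\lambda$-isotypic. Then $f^nm$ has degree $j+nd$. Its isotypic components have types $V^{\lambda'}$ with $\lambda' \leq \lambda+n\eta$. Thus $f^nm \neq 0$ implies:
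\[
j+nd \leq \nu(\lambda)+n\nu(\eta)+C.
\]
This fails for large $n$, which proves the proposition.

\subsection{Proof of Proposition \ref{p:kernel}}

\subsubsection{Reduction}

For $\mu \in \Lambda^+$, let $j_\mu:\Gr_G^\mu \to \Gr_G$ be the $G(O)$-orbit of $t^\mu$. Let $\Phi_\mu:\sH_x^{sph} \to \Vect$ be the $!$-fiber at $t^\mu$, shifted by $[\langle 2\rho,\mu\rangle]$. With this shift, $\tp(j_\mu^!\sK') = \tp(\Phi_\mu(\sK'))$ for compact $\sK'$.

Let $\nabla_\mu$ be the $*$-extension of the constant perverse sheaf on $\Gr_G^\mu$. The orbit $\Gr_G^\mu$ is affine over a partial flag variety of $G$. So Artin vanishing gives:
\[
\tp(\nabla_\mu \star \sF) \leq \tp(\sF) + \dim G/B.
\]
A compact $\sK'$ is a finite extension of the objects $j_{\mu,*}j_\mu^!\sK'$, and hence of objects $\nabla_\mu[-i]$ with $i \leq \tp(\Phi_\mu(\sK'))$. It therefore suffices to find a constant $C$ with:
\begin{equation}\label{eq:local}
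\tp\big(\Phi_\mu(\IC_\lambda \star \sK)\big) \leq \nu_Z(\lambda)+C
\quad \text{for all } \lambda,\mu \in \Lambda^+.
\end{equation}

\subsubsection{}

The module $M_{\Phi_\mu}$ of \S \ref{sss:duality} is a costalk of the regular perverse sheaf on $\Gr_G$, and its cohomology is known.

\begin{thm}[Arkhipov-Bezrukavnikov-Ginzburg, {\cite[Theorem 8.5.2]{abg}}]\label{t:abg}

As a graded $\cG$-equivariant $A$-module, $H^*(M_{\Phi_\mu})$ is isomorphic to $R_\mu$.

\end{thm}

See also \cite[\S 6]{ar} and \cite{gr}. Depending on conventions, $\mu$ may have to be replaced by $(-\mu)^+$ on one side. This has no effect below, since our bounds are uniform in $\mu$.

\subsubsection{}

The $A$-module $H^*(\sK)$ is finitely generated and supported on $Z$. Consider the graded equivariant $R$-modules:
\[
Q_j = \on{Tor}_j^A(H^*(\sK),R), \qquad 0 \leq j \leq \dim\cg.
\]
They are finitely generated and killed by a power of $I_Z$. We claim that if $V^\lambda$ occurs in $Q_j$ in degree $d$, then:
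\begin{equation}\label{eq:tor}
d \leq \nu_Z(\lambda)+C.
\end{equation}

First consider the ring $R_Z = (R/I_ZR)_{\mathrm{red}}$. Let $E$ be the relative spectrum of $\bigoplus_{\mu \in \Lambda^+}\sO(\mu)$ over $\widetilde{\sN}$, so that $R = \Gamma(E,\sO_E)$. By global generation, $E$ is closed in $\widetilde{\sN} \times_{\cg} \Spec R$. Thus $E \to \Spec R$ is proper and dominant, hence surjective. It follows that an element of $R_\mu$ with non-zero image in $R_Z$ is non-zero at some point of $\widetilde{\sN}$ above $Z$. By Lemma \ref{l:weights}, the ring $R_Z$ satisfies \eqref{eq:tor} with $C = 0$.

Next, $Q_j$ has a finite equivariant graded filtration whose quotients $Q$ are finitely generated $R_Z$-modules. Let $\check{N}$ be a maximal unipotent subgroup of $\cG$. Then $Q^{\check{N}} = (Q \otimes \sO(\cG/\check{N}))^{\cG}$ is finitely generated over $R_Z^{\check{N}}$, by Hilbert's theorem. Choose finitely many generators, of weights $\lambda_i$ and degrees $d_i$. If $V^\lambda$ occurs in $Q$ in degree $d$, then $V^{\lambda-\lambda_i}$ occurs in $R_Z$ in degree $d-d_i$ for some $i$. So:
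\[
d \leq \nu_Z(\lambda-\lambda_i)+d_i \leq \nu_Z(\lambda)+\nu_Z(\lambda_i)+d_i.
\]
This proves \eqref{eq:tor}.

\subsubsection{}

Finally, we have:
\[
\Phi_\mu(\IC_\lambda \star \sK) = (V^\lambda \otimes \sK \otimes_A M_{\Phi_\mu})^{\cG}.
\]
By the K\"unneth spectral sequence and Theorem \ref{t:abg}, its cohomology in degree $n$ is filtered by subquotients of the degree $n+j$ parts of $(V^\lambda \otimes Q_j)^{\cG}$. These vanish for $n > \nu_Z(\lambda)+C$, by \eqref{eq:tor} applied to the dual of $V^\lambda$. We obtain \eqref{eq:local}, and with it Proposition \ref{p:kernel}.

\section{Proofs of the corollaries}\label{s:cor}

\subsection{Recovering the Arthur filtration}

\subsubsection{Proof of Corollary \ref{c:exponents}}

The closed invariant sets $Z$ with $\sF \in \Shv(\sY)_{x,Z}$ form a finite collection. It is stable under intersection by \S \ref{sss:supports}, and it contains $\sN$ by Remark \ref{r:all}. Let $Z$ be its smallest member. By Theorem \ref{t:main}, $\sF$ has exponent at most $\nu$ if and only if $Z \subset \sN_\nu$. This is equivalent to $\nu_Z \leq \nu$.

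\subsubsection{Proof of Corollary \ref{c:indep}}

An orbit $\bO$ is determined by $h_{\bO}$, and hence by $\nu_{\bO}$. Put $Z_1 = \sN_{\nu_{\bO}}$ and $Z_0 = Z_1 \setminus \bO$. Then $Z_0$ is the union of the sets $\sN_{\nu_{\bO'}}$ over the orbits $\bO' \subset Z_0$.

By Mayer-Vietoris, $\Shv(\sY)_{x,Z \cup Z'}$ is generated by $\Shv(\sY)_{x,Z}$ and $\Shv(\sY)_{x,Z'}$. So Theorem \ref{t:main} describes both $\Shv(\sY)_{x,Z_0}$ and $\Shv(\sY)_{x,Z_1}$ by growth conditions. It then also determines the right adjoints of their inclusions, and the functor:
\[
\Gamma_{\bO} \star - = \on{Cone}(\Gamma_{Z_0} \star - \to \Gamma_{Z_1} \star -).
\]
Here $\Gamma_{\bO}$ is the local cohomology of $A$ along the locally closed subset $\bO$.

Let $Z$ be arbitrary. If $\bO \not\subset Z$, then $\Gamma_{\bO} \star \Gamma_Z = 0$. Moreover, the cone of $\Gamma_Z \to \Gamma_{\sN}$ is a finite extension of these $\Gamma_{\bO}$. By Remark \ref{r:all}, $\Shv(\sY)_{x,Z}$ is therefore the common kernel of the functors $\Gamma_{\bO} \star -$ with $\bO \not\subset Z$.

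\subsection{Proof of Corollary \ref{c:operations}}

Tensor product and pullback commute with colimits. By Theorem \ref{t:main}, it is enough to see what they do to exponents.

\subsubsection{}

Let $\sF_1$ and $\sF_2$ have exponents at most $\nu_1$ and $\nu_2$. For $s:S \to \sY_\kappa$ with $\dim S \leq n$, apply Lemma \ref{l:bounded} to the diagonal of $S$. Together with \eqref{eq:test}, this gives:
\[
\tp\big(s^!(\sF_1 \sotimes \sF_2)\big) \leq (\nu_1+\nu_2-2\nu_{\reg})(\kappa)+C_n \leq (\nu-\nu_{\reg})(\kappa)+C_n.
\]
By Lemmas \ref{l:bounded} and \ref{l:test}, the product has exponent at most $\nu$. Taking $\nu_2 = \nu_{\reg}$ and using Remark \ref{r:all}, we obtain the statement about ideals. This proves (1).

\subsubsection{}

Let $G$ be almost simple and put $Z = \sN \setminus \bO_{\reg}$. The labels of a weighted Dynkin diagram are at most $2$. So $2\rho - h_{\bO}$ is dominant and non-zero for $\bO \subset Z$, and it is therefore strictly positive on non-zero elements of the dominant cone. Hence $\nu_Z \leq (1-\frac{1}{n})\nu_{\reg}$ for some $n$.

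By (1) and induction, a product of $j \leq n$ objects of $\Shv(\sY)_Z$ lies in the subcategory attached to the seminorm $(1-\frac{j}{n})\nu_{\reg}$. The case $j = n$ is (2).

\subsubsection{}

Let $P$ be an $H$-bundle of type $\kappa$, with a good reduction of degree $\mu$ to the Borel subgroup $B_H$. The parabolic subgroup of $G$ defined by $\kappa$ contains $B_H$. So it contains a Borel subgroup of $G$ containing $B_H$, and $\kappa$ is dominant for this Borel.

The bundle $f(P)$ has a reduction of degree $\mu$ to this Borel. Both $\mu$ and its $G$-dominant conjugate are within a bounded distance of $\kappa$. By \eqref{eq:sandwich}, the same is true of the type of $f(P)$.

Now let $\sF$ have exponent at most $\nu$, and let $s:S \to \Bun_{H,D}$ land in the stratum of type $\kappa$, with $\dim S \leq n$. By \eqref{eq:test} for $f \circ s$, we have:
\[
\tp(s^!f^!\sF) \leq (\nu-\nu_{\reg}^G)(\kappa)+C_n \leq (\nu'-\nu_{\reg}^H)(\kappa)+C_n.
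\]
So $f^!\sF$ has exponent at most $\nu'$. Finally, $\nu_{\reg}^G(\kappa)$ is the sum of the positive weights of $\kappa$ on $\fg$, and $\on{Lie}(H) \subset \fg$. Hence $\nu_{\reg}^H \leq \nu_{\reg}^G$, and we may take $\nu = \nu' = 0$. This proves (3).

\end{document}
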